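\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}

\centerline{\bf Chern classes of nef vector bundles and singular spaces}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

\subsection{}
Let $\tau:Z\to Y$ be a surjective holomorphic mapping of compact complex spaces, with connected fibers, and let $E$ be a holomorphic vector bundle on $Z$. We say that a cohomology class on $Z$ {\it descends} if it is the pullback of a class on $Y$, and we call the latter a {\it lift}. When $Y$ is singular, pushing the Chern classes $c^k(E)$ forward gives only homology classes. Lifts, if they exist, can be multiplied, and they can be evaluated on cycles inside the singular set. For a class of positive degree to descend it must vanish on every fiber, but this is not sufficient.

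The basic example is a toroidal resolution $\tau:\overline X_\Sigma\to\overline X$ of the Baily-Borel compactification of a Hermitian locally symmetric space $X=\Gamma\backslash D$. An automorphic vector bundle on $X$ has a canonical extension $\overline E_\Sigma$ to $\overline X_\Sigma$ \cite{Mu}. Goresky and Pardon \cite{GP} proved that each $c^k(\overline E_\Sigma)$ has a canonical lift to $H^{2k}(\overline X;\C)$, by patching connections induced from the boundary strata.

Looijenga \cite{Lo} extended their construction to stratified varieties which carry compatible holomorphic retractions, together with flat connections of constant holonomy along the fibers of these retractions. He also showed that the lifts of \cite{GP} lie in the Hodge filtration $F^k$ and need not be real. Esnault and Harris \cite{EH} found $\ell$-adic lifts for Shimura varieties of Hodge type. In characteristic $p$, van der Geer and Looijenga \cite{GL} lifted the Chern classes of the Hodge bundle to the Chow cohomology of the Satake compactification of $\mathcal A_g$. For the reductive Borel-Serre compactification see \cite{Z}, \cite{N}.

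\subsection{}
All these constructions use special structure on $Y$. We show that positivity of the bundle is enough.

\subsection*{Theorem A}
{\it Suppose that $\tau$ is a morphism of projective varieties, or that $Z$ is a compact K\"ahler manifold. Let $E$ be a nef vector bundle on $Z$ whose real first Chern class vanishes on every fiber of $\tau$. Then every Chern class of $E$ has a canonical lift
\[ \bar c^k(E)\in F^kH^{2k}(Y;\C). \]
These lifts commute with base change, and they satisfy every polynomial relation which holds among the Chern classes of such bundles. There are also (noncanonical) lifts to $H^{2k}(Y;\Q)$ which satisfy all these relations.}
\medskip

Nothing is assumed about the singularities of $Y$, and $\tau$ need be neither birational nor flat. The bundle $\overline E_\Sigma$ satisfies the hypothesis after a twist by a line bundle from $\overline X$, so the existence theorem of \cite{GP} is a special case (Theorem \ref{thm-BB}). Another is the logarithmic cotangent bundle whenever it is nef (Corollary \ref{cor-log}).

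In the projective case there is a converse. Say that $E$ is {\it numerically flat on the fibers} if its pullback to every nonsingular projective curve which maps into a fiber is semistable of degree $0$.

\subsection*{Theorem B}
{\it Suppose that $\tau$ is a morphism of projective varieties and that $E$ is numerically flat on the fibers. Let $H$ be an ample line bundle on $Y$. The following are equivalent.
\begin{enumerate}
\item[(a)] $E\otimes\tau^*H^N$ is nef for some $N$.
\item[(b)] The second Chern character $\ch^2(E)$ has degree $0$ on every irreducible surface $S\subset Z$ with $\dim\tau(S)\le1$.
\item[(c)] All the rational Chern classes of $E$ descend.
\item[(d)] There are finite surjective morphisms $Z'\to Z$ and $Y'\to Y$, and a morphism $Z'\to Y'$ over $\tau$, such that the pullback of $E$ to $Z'$ is topologically the pullback of a complex vector bundle on $Y'$.
\end{enumerate}}
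\medskip

In particular, if a bundle is nef on the fibers and its first two Chern classes descend, then they all do.

Under a stronger hypothesis the lifts exist modulo rational equivalence. Let $A^*(Y)$ be the operational Chow ring with rational coefficients \cite[Ch.~17]{Fu}. Call a bundle {\it unipotent} if it is an iterated extension of trivial line bundles.

\subsection*{Theorem C}
{\it Suppose that $\tau$ is a morphism of projective varieties and that $E$ is unipotent on every nonsingular projective curve which maps into a fiber. Then $c^k(E)\in A^k(Z)$ is the pullback of a unique class in $A^k(Y)$. This applies to every automorphic vector bundle and every Baily-Borel compactification (with $\Gamma$ neat).}
\medskip

For $\overline X$ itself, the assertions of Theorem A can also be deduced from \cite{GP} and \S\ref{sec-weights}. The new statement in that case is Theorem C.

\subsection{}
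The proof of Theorem A runs as follows. By mixed Hodge theory, a class $\alpha$ of type $(k,k)$ descends as soon as $g_0^*\alpha=g_1^*\alpha$ for any two maps $g_0,g_1:T\to Z$ with $\tau g_0=\tau g_1$. In the projective case one may assume that $g_0$ and $g_1$ come from sections $s_0,s_1$ of a family of curves over $T$. The divisor $(n+1)s_1-ns_0$ has degree one on these curves, so a multiple of it is effective modulo a divisor from $T$. If $\alpha$ is a Segre class of $E$, it follows that $(n+1)g_1^*\alpha-ng_0^*\alpha$ contains a positive current. Now let $n\to\infty$, and then exchange the two sections. This argument determines all the real $(k,k)$-classes which descend (Theorem \ref{thm-positive}).

In the K\"ahler case the fibers may contain no curves. There we move almost all the volume of a fiber onto a connected divisor and use induction on the dimension. The idea of concentrating volume comes from Demailly and P\u aun \cite{DP}.

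Our positive classes are a cohomological version of the universally pseudoeffective classes of Fulger and Lehmann \cite{FL}. Related questions are treated in \cite{Le} (numerical descent of divisors), \cite{DJV} (pushforwards of positive classes) and \cite{GKPT} (descent of bundles to klt spaces). When $Y$ is a point and $Z$ is nonsingular, Theorem A is the vanishing of the Chern classes of a numerically flat bundle \cite{DPS}.

\subsection{}
Two points are left open. Our lift to $\overline X$ is the $(k,k)$-component of the Goresky-Pardon lift in Deligne's bigrading, and we have not proved that the other components of their lift vanish. Also, we have no analogue of Theorem B for K\"ahler manifolds.

\section{Descent and weights}\label{sec-weights}

\subsection{}
A {\it variety} is a reduced projective scheme over $\C$, possibly reducible. Except in \S\ref{sec-kahler}, $\tau:Z\to Y$ is a surjective morphism of varieties with connected fibers, $H$ is an ample line bundle on $Y$, and $h=\tau^*c^1(H)$. Bundles have constant rank. An irreducible subvariety $S\subset Z$ is {\it contracted} if $\dim\tau(S)<\dim S$.

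A {\it test variety} is a nonsingular connected variety. An {\it alteration} is a generically finite surjection of test varieties. It induces injections on rational cohomology and on rational Chow groups. A {\it pair} consists of two morphisms $g_0,g_1:T\to Z$ from a test variety such that $\tau g_0=\tau g_1$.

\subsection{}
We recall some facts from \cite{De}. The group $H^n(Y)$ has a mixed Hodge structure with weights $\le n$. If $T_0\to Y$ and $T_1\to T_0\times_YT_0$ are surjections from nonsingular varieties, then
\begin{equation}\label{eqn-weight}
0\to\Gr^W_nH^n(Y)\to H^n(T_0)\rightrightarrows H^n(T_1)
\end{equation}
is exact. Every mixed Hodge structure has a bigrading $I^{p,q}$ over $\C$ which splits both filtrations, is functorial, and is compatible with tensor products.

Write $I^k(Y)$ for the piece $I^{k,k}$ of $H^{2k}(Y;\C)$. It lies in $F^k$, and it is $H^{k,k}(Y)$ if $Y$ is nonsingular. The sum $\bigoplus_kI^k(Y)$ is a subalgebra. The Chern classes of a vector bundle on $Z$ lie in the spaces $I^k(Z)$, because the bundle is pulled back from the product of a Grassmannian and a projective space.

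\begin{lem}\label{lem-descent}
The mapping $\tau^*:I^k(Y)\to I^k(Z)$ is injective. For $\alpha\in I^k(Z)$ the following are equivalent: $\alpha$ descends; $g_0^*\alpha=g_1^*\alpha$ for every pair; $\alpha\in\tau^*I^k(Y)$.
\end{lem}

\subsection{Proof}
Choose $T_0\to Y$ so that it factors through a surjection $T_0\to Z$. By (\ref{eqn-weight}), $I^k(Y)$ is the equalizer of $H^{k,k}(T_0)\rightrightarrows H^{k,k}(T_1)$. By the same sequence for $Z$, the mapping $I^k(Z)\to H^{k,k}(T_0)$ is injective. Each component of $T_1$ defines a pair, so the second condition implies the third. The other implications are clear. \qed

\subsection{}\label{subsec-lifts}
If $\alpha\in I^k(Z)$ descends, its {\it canonical lift} is its unique lift in $I^k(Y)$. By uniqueness, canonical lifts preserve sums and products, and they are compatible with any commutative square whose vertical arrows are mappings such as $\tau$. (The role of the top weight was pointed out by Zucker; see \cite{GP}.)

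Rational lifts come from a standard argument, cf.\ \cite{Mg}. Let $R$ be the algebra of rational classes in $\bigoplus I^k(Z)$ which descend. Consider the algebraic group over $\Q$ of triples $(u,v,t)$ with the following properties: $u$ and $v$ are automorphisms of the graded algebras $H^*(Y)$ and $H^*(Z)$ with $\tau^*u=v\tau^*$; they preserve $W$ and act on $\Gr^W_w$ by the scalar $t^w$; and $v=t^{2k}$ on $R^{2k}$. The homomorphism $t$ to $\mathbb G_m$ has unipotent kernel. It is surjective, since we may act by $t^{p+q}$ on $I^{p,q}$. So a maximal torus defined over $\Q$ maps isomorphically to $\mathbb G_m$.

Let $P^k\subset H^{2k}(Y;\Q)$ be the subspace on which this torus has weight $2k$. Then $P=\bigoplus P^k$ is a subalgebra. Since $P^k\cong\Gr^W_{2k}H^{2k}(Y)$, the mapping $\tau^*$ is injective on $P$. By equivariance $R\subset\tau^*P$. This gives an algebra homomorphism $R\to H^*(Y;\Q)$ which lifts every class in $R$.

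So, to prove Theorem A, we need only show that the Chern classes descend.

\section{Chains of curves}

\subsection{}
A pair $g_0,g_1:T\to Z$ is {\it elementary} if there are a test variety $V$, morphisms $f:V\to T$ and $g:V\to Z$ with $\tau g=\tau g_0f$, and a dense open set $T^\circ\subset T$, such that
\begin{enumerate}
\item $f$ is smooth over $T^\circ$, and its fibers there are connected curves;
\item $f$ has sections $s_0,s_1$ over $T^\circ$ with $gs_i=g_i$.
\end{enumerate}

\begin{lem}\label{lem-chain}
Let $g_0,g_1:T\to Z$ be a pair. After an alteration of $T$ there is a finite sequence of morphisms $T\to Z$, beginning with $g_0$ and ending with $g_1$, in which consecutive terms form elementary pairs.
\end{lem}

\subsection{Proof}
Let $\Omega$ be an algebraic closure of $\C(T)$. The projective $\Omega$-scheme $Z\times_Y\operatorname{Spec}\Omega$ is connected, because the set of points of $Y$ with geometrically connected fiber is constructible and contains all closed points. So its two points $g_0,g_1$ are joined by a chain of nonsingular connected projective curves which map to it. The curves and the points of the chain are defined over a finite extension of $\C(T)$. Replace $T$ by a test variety with this function field on which all these points define morphisms to $Z$. For each curve take a nonsingular projective model $V$ on which the maps to $T$ and $Z$ are morphisms. \qed

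\begin{lem}\label{lem-big}
There are an integer $N>0$ and finitely many morphisms $e_j:B_j\to Z$ from test varieties, with decompositions
\[ Ne_j^*h=a_j+[\Delta_j]\qquad(a_j\text{ ample},\ \Delta_j\text{ an effective divisor}), \]
which have the following property. For every morphism $g:T\to Z$ from a test variety there is, after an alteration of $T$, a morphism $b:T\to B_j$ for some $j$, such that $(g,e_jb)$ is a pair and $b(T)\not\subset\Delta_j$.
\end{lem}

\subsection{Proof}
We treat those $g$ for which $\tau g(T)$ lies in a given closed set $Y_1\subset Y$, by Noetherian induction on $Y_1$. We may assume that $Y_1$ is irreducible. Choose $e:B\to Z$ so that $\tau e$ is generically finite onto $Y_1$. Then $e^*h$ is big, and Kodaira's lemma gives $Ne^*h=a+[\Delta]$. The set $Y_2=\tau e(\Delta)$ is a proper closed subset of $Y_1$, to which the induction applies. If $\tau g(T)\not\subset Y_2$, replace $T$ by a resolution of a subvariety of $B\times_YT$ which is generically finite onto $T$. Finally $N$ may be increased at will, since $h$ is nef. \qed

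\section{Positive classes}

\subsection{}\label{subsec-currents}
For a real $(k,k)$-class $\xi$ on a compact K\"ahler manifold $T$, write $\xi\ge0$ if $\xi$ contains a closed positive current. These classes form a closed convex cone. The cone contains the classes of effective cycles, and it is preserved by Gysin homomorphisms and by multiplication with nef $(1,1)$-classes. If $\omega$ is a K\"ahler class then, on this cone, the {\it mass} $\int_T\xi\,\omega^{\dim T-k}$ bounds a norm of $\xi$. In particular $\xi\ge0$ and $-\xi\ge0$ imply $\xi=0$.

We call a real class $\alpha\in I^k(Z)$ {\it positive} if $g^*\alpha\ge0$ for every morphism $g:T\to Z$ from a test variety.

\begin{thm}\label{thm-positive}
For a real class $\alpha\in I^k(Z)$ the following are equivalent.
\begin{enumerate}
\item $\alpha$ descends.
\item $Ch^k+\alpha$ and $Ch^k-\alpha$ are positive for some constant $C$.
\item $Ch^k+\alpha$ is positive for some constant $C$, and $\int_S\alpha=0$ for every contracted subvariety $S$ of dimension $k$.
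\end{enumerate}
\end{thm}

\subsection{Proof}
Assume (1), and take the data of Lemma \ref{lem-big}. For large $M$ the classes $Ma_j^k\pm e_j^*\alpha$ contain smooth positive forms. Let $g:T\to Z$ be given. Positivity can be checked after an alteration, so we may assume that $b:T\to B_j$ exists. The classes $u=Ng^*h$ and $v=b^*a_j$ are nef, and $u-v$ is effective. Hence
\[ u^k-v^k=(u-v)(u^{k-1}+\dots+v^{k-1})\ge0. \]
Since $\alpha$ descends, $g^*\alpha=b^*e_j^*\alpha$. Therefore $Mu^k\pm g^*\alpha\ge0$, which is (2).

Condition (2) implies (3), because $\int_Sh^k=0$ if $S$ is contracted.

Assume (3). After adding $Ch^k$ we may suppose that $\alpha$ is positive. By Lemmas \ref{lem-descent} and \ref{lem-chain} it suffices to show $g_0^*\alpha=g_1^*\alpha$ for an elementary pair. Put $a=g^*\alpha$ and $m=\dim T$.

First we show that $f_*a\in H^{2k-2}(T;\R)$ vanishes. We may assume $1\le k\le m+1$. We have $f_*a\ge0$. Its mass with respect to a very ample class is the integral of $a$ over the cycle $f^{-1}(T_1)$, where $T_1\subset T$ is a general complete intersection of dimension $k-1$. Each component of this cycle has dimension $k$, and its image in $Y$ has dimension $<k$. So the mass is $0$ by (3), and $f_*a=0$.

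Next let $\Delta$ be any divisor on $V$ which has positive degree on the general fiber of $f$. Then $f_*\mathcal O(q\Delta)\ne0$ for some $q>0$. Hence $q\Delta+f^*M$ is linearly equivalent to an effective divisor $\Delta'$, for some divisor $M$ on $T$. Positivity of $\alpha$, applied to resolutions of the components of $\Delta'$, gives $a\,[\Delta']\ge0$. Since $f_*(a\,f^*[M])=(f_*a)[M]=0$, we obtain
\begin{equation}\label{eqn-key}
f_*(a\,[\Delta])\ge0 .
\end{equation}

Let $\Delta_i$ be the closure of $s_i(T^\circ)$. It maps birationally to $T$, and $g=g_if$ on it. So $f_*(a\,[\Delta_i])=g_i^*\alpha$. Apply (\ref{eqn-key}) to $\Delta=(n+1)\Delta_1-n\Delta_0$, divide by $n$, and let $n\to\infty$. This gives $g_1^*\alpha-g_0^*\alpha\ge0$. By symmetry the difference is $0$. \qed

\medskip
The next result, together with \S\ref{subsec-lifts}, proves Theorem A for projective varieties.

\begin{prop}\label{prop-nef}
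If $E$ is nef and has degree $0$ on every contracted curve, then its Chern classes descend.
\end{prop}

\subsection{Proof}
Let $r$ be the rank of $E$, let $\pi:\mathbb P(E)\to Z$ be the bundle of one-dimensional quotients, and put $\xi=c^1(\mathcal O(1))$. This class is nef. The Segre classes
\begin{equation}\label{eqn-segre}
\sigma^k(E)=\pi_*(\xi^{r-1+k})
\end{equation}
generate the same algebra as the Chern classes. They commute with pullback, so they are positive by \S\ref{subsec-currents}. It remains to show that $\int_T\sigma^k(E)=0$ if $T$ is a resolution of a contracted subvariety of dimension $k$.

If not, then $\xi$ is big on $\mathbb P(E_T)$. So $q\xi-\pi^*A$ is the class of an effective divisor $\Theta$, for some $q>0$ and some ample class $A$ on $T$. Through every point of $T$ there is an irreducible curve $B$ which maps to a point of $Y$. Choose $B$ with $\pi^{-1}(B)\not\subset\Theta$. Then
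\[ 0\le\xi^{r-1}\cdot\Theta\cdot\pi^{-1}(B)=q\deg(E|B)-A\cdot B<0, \]
which is a contradiction. \qed

\section{The second Chern character}

\subsection{}
In this section $E$ is numerically flat on the fibers and satisfies condition (b) of Theorem B. For a bundle on a curve, $\mu_{\min}$ denotes the least slope of a quotient bundle. The bundle is nef if and only if $\mu_{\min}\ge0$.

We use two theorems about a slope stable vector bundle $G$ of rank $r$ on a polarized nonsingular surface. Bogomolov's inequality says that $\ch^2(G)\le c^1(G)^2/2r$. If equality holds, then $G$ has a Hermitian metric whose curvature is a scalar $2$-form times the identity (\cite{Do}, \cite[Ch.~IV]{Ko}). In that case the pullback of $G$ to any nonsingular curve is semistable, since curvature decreases in subbundles. The way we apply these theorems to a fibered surface is familiar from the relative Bogomolov inequality, cf.\ \cite{Mw}.

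\begin{lem}\label{lem-slopes}
If $g_0,g_1:T\to Z$ is an elementary pair and $T$ is a curve, then $\mu_{\min}(g_0^*E)=\mu_{\min}(g_1^*E)$.
\end{lem}

\subsection{Proof}
Here $V$ is a surface and the sections $s_i$ extend over $T$. Write $E$ for $g^*E$. By (b) we have $\ch^2(E)=0$. Let $F$ be the class of a fiber of $f$ and let $A$ be ample on $V$. For subsheaves $E'\subset E$ the numbers $c^1(E')\cdot A$ are bounded above, and $c^1(E')\cdot F\le0$ by semistability on the general fiber. The slope of $E$ with respect to $A+tF$ does not depend on $t$. So for large $t$, every subsheaf whose slope is at least that of $E$ satisfies $c^1(E')\cdot F=0$.

Fix such a $t$. Refine the Harder-Narasimhan filtration of $E$ to one whose quotients $G_1,\dots,G_n$ are torsion-free and stable, with nonincreasing slopes. Each term of this filtration has slope at least that of $E$. Hence $c^1(G_j)\cdot F=0$ for all $j$. By the Hodge index theorem $c^1(G_j)^2\le0$, with equality only if $c^1(G_j)$ is numerically a multiple of $F$. Let $r_j$ be the rank of $G_j$ and let $\ell_j$ be the length of $G_j^{**}/G_j$. Then
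\[ 0=\ch^2(E)=\sum_j\bigl(\ch^2(G_j^{**})-\ell_j\bigr)\le\sum_j\Bigl(\frac{c^1(G_j)^2}{2r_j}-\ell_j\Bigr)\le0. \]
So equality holds in every term. Thus $G_j$ is locally free, it is semistable on every curve, and $c^1(G_j)\equiv r_j\mu_jF$ for some $\mu_j\in\Q$. The slope of $G_j$ is $\mu_j(A\cdot F)$, so $\mu_1\ge\dots\ge\mu_n$. It follows that $s_i^*E$ is filtered with semistable quotients of slopes $\mu_1\ge\dots\ge\mu_n$. Hence $\mu_{\min}(s_i^*E)=\mu_n$ for $i=0,1$. \qed

\begin{prop}\label{prop-ba}
$E\otimes\tau^*H^{N'}$ is nef for some $N'$.
\end{prop}

\subsection{Proof}
Take the data of Lemma \ref{lem-big}, and choose an integer $M>0$ so that each $e_j^*E$ becomes nef when twisted by $Ma_j$. Let $g:T\to Z$ be a morphism from a nonsingular curve. Nefness on $T$ may be checked on a finite cover. So we may assume that $b:T\to B_j$ exists, and that $g$ is joined to $e_jb$ by elementary pairs. By Lemma \ref{lem-slopes},
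\[ \mu_{\min}(g^*E)=\mu_{\min}(b^*e_j^*E)\ge-M\deg b^*a_j\ge-MN\deg g^*h. \]
Take $N'=MN$. \qed

\section{Proof of Theorem B}

\subsection{}
Proposition \ref{prop-ba} says that (b) implies (a). Proposition \ref{prop-nef} shows that (a) implies (c), since $\ch(E)=\ch(E\otimes\tau^*H^N)e^{-Nh}$. Condition (d) implies (b), because a contracted surface in $Z$ is the image of a surface in $Z'$ whose image in $Y'$ has dimension $\le1$. It remains to deduce (d) from (c).

\subsection{}
By a {\it finite cover} we mean a finite surjective morphism of varieties. Bhatt \cite[Theorem 1.1]{Bh} proved that a cohomology class of positive degree, with coefficients in a finite abelian group, dies on a finite cover. This has three consequences.
\begin{enumerate}
\item A rational class $x$ of positive degree becomes integral on a finite cover. (If $nx$ comes from an integral class, kill the reduction of that class modulo $n$.)
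\item An integral torsion class of degree $\ge2$ dies on a finite cover, since it is a Bockstein.
\item Let $P\to Q$ be a fibration whose base and fiber are simply connected, and whose fiber has finite homotopy groups. Then a continuous map from a variety to $Q$ lifts to $P$ on a finite cover. (Kill the obstructions in the Moore-Postnikov tower one at a time. Only finitely many occur, since finite covers preserve the dimension.)
\end{enumerate}

Let $r$ be the rank of $E$. The Chern classes give a map
\[ BU(r)\to Q=\prod_{k=1}^rK(\mathbb Z,2k), \]
which we take to be a fibration. It is a rational equivalence and an isomorphism on $\pi_2$, and $\pi_3Q=0$. So its fiber $\Phi$ is $2$-connected and has finite homotopy groups.

Assume (c), and choose rational lifts of $c^1(E),\dots,c^r(E)$. By (1) and (3), on a finite cover $Y'$ they are the Chern classes of a topological bundle $E'$ of rank $r$. By (2), the bundles $E$ and $E'$ have the same integral Chern classes on a finite cover $Z'$ of $(Z\times_YY')_{\rm red}$. They therefore define a map from $Z'$ to the simply connected space $BU(r)\times_QBU(r)$. The diagonal map from $BU(r)$ to this space has homotopy fiber $\Omega\Phi$. By (3), the two bundles become isomorphic on a further finite cover. \qed

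\subsection{Examples}
(i) Let $A$ be an elliptic curve, let $\tau:A\times A\to A$ be a projection, and let $\mathcal P$ be the Poincar\'e bundle. Then $\mathcal P\oplus\mathcal P^{-1}$ is numerically flat on the fibers and has $c^1=0$. But its second Chern class has degree $2$ and does not descend. So (b) is not automatic.

(ii) Let $Z=\mathbb P^3$ and let $Y$ be a point. The bundle $\mathcal O(2)\oplus\Omega^1(1)^{\oplus3}\oplus T(-1)$ has Chern character $13+x^3$, where $x$ is the hyperplane class. So without a hypothesis on the fibers, the first two Chern classes do not control the third.

(iii) Let $Y$ be a point. The canonical bundle of an Enriques surface shows that Theorem A fails over $\mathbb Z$, and that (d) requires a cover. A nontorsion line bundle of degree $0$ on an elliptic curve shows that Theorem C fails for general nef bundles.

\section{Chow cohomology}

\begin{thm}\label{thm-chow}
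Suppose that $E$ is unipotent on every nonsingular projective curve which maps into a fiber of $\tau$. Then $c^k(E)\in A^k(Z)$ is the pullback of a unique class in $A^k(Y)$.
\end{thm}

\subsection{Proof}
For any proper surjection $Z\to Y$, the sequence
\[ 0\to A^*(Y)\to A^*(Z)\rightrightarrows A^*(Z\times_YZ) \]
is exact with rational coefficients \cite[Theorem 2.3]{Ki}. By this and Lemma \ref{lem-chain}, it suffices to show that for an elementary pair, $g_0^*E$ and $g_1^*E$ have the same Chern classes in $A^*(T)$.

Shrink $T^\circ$ so that $f_*g^*E$ is free there and commutes with base change. A basis element gives a nonzero section of $g^*E$ on each fiber. Such a section has no zeros, by semistability, and the quotient by it is again unipotent. Repeating this, we obtain a complete flag in $g^*E$ over $f^{-1}(T^\circ)$, with trivializations of its successive quotients.

Pull the flag back by $s_0$ and by $s_1$. After blowing up $T$ outside $T^\circ$, we obtain flags of subbundles in $g_0^*E$ and $g_1^*E$. Let $L_{j,0}$ and $L_{j,1}$ be their successive quotients. The trivializations identify $L_{j,0}$ with $L_{j,1}$ over $T^\circ$. We claim that this identification has no zeros or poles on $T$, which will prove the theorem. The claim may be checked on nonsingular curves $B\to T$ whose image meets $T^\circ$.

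Compactify the family induced over $B$ to a nonsingular surface $S\to B$ on which the map to $V$ extends, and on which the flag extends to a flag of subbundles $E_j\subset E_S$. By semistability, $E_j$ has degree $\le0$ on each component of each fiber. Its degree on the whole fiber is $0$, so its degree on each component is $0$. Let $\Theta_j$ be the divisor of the trivializing section of $E_j/E_{j-1}$. It is supported in fibers and has degree $0$ on all their components. By Zariski's lemma it is the pullback of a $\Q$-divisor on $B$. Hence $s_0^*\Theta_j=s_1^*\Theta_j$, as claimed. \qed

\section{K\"ahler manifolds}\label{sec-kahler}

\subsection{}
In this section $Z$ is a compact K\"ahler manifold and $Y$ is a compact complex space. Test varieties are replaced by connected compact K\"ahler manifolds, and all modifications are taken to be such manifolds. The cohomology of $Y$ has a mixed Hodge structure, constructed from K\"ahler hypercoverings \cite{Fj}, and \S\ref{sec-weights} applies without change. We use four facts about $(1,1)$-classes on a compact K\"ahler manifold of dimension $n$.
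\begin{enumerate}
\item[(K1)] If $u,v$ are nef and $u^n>nu^{n-1}v$, then $u-v$ is big \cite{P}.
\item[(K2)] On a suitable modification, a big class is the sum of a K\"ahler class and an effective $\R$-divisor \cite{Dm}, \cite{DP}.
\item[(K3)] A class $u$ is nef if $\int_Su\,\omega^{\dim S-1}\ge0$ for every K\"ahler class $\omega$ and every irreducible analytic subset $S$ of positive dimension \cite{DP}.
\item[(K4)] If $u,v$ are nef and $\beta$ is a product of $n-k$ nef classes, then $(u^k\beta)(v^k\beta)^{k-1}\le(uv^{k-1}\beta)^k$. This is the Khovanskii-Teissier inequality; it follows from the mixed Hodge index theorem \cite{DN}.
\end{enumerate}

\subsection{}\label{subsec-vertical}
Let $f:V\to T$ be a surjection of connected compact K\"ahler manifolds, with connected fibers. Put $m=\dim T$ and $n=\dim V=m+d$, and assume $d\ge1$. Fix a K\"ahler class $\omega$ on $V$. Let $\eta$ be the pullback of a K\"ahler class of volume $1$ on $T$, so that $\eta^m$ is the class of a general fiber. Pullbacks to modifications of $V$ will keep their names. A prime divisor is {\it horizontal} if it maps onto $T$, and {\it vertical} otherwise.

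Let $\Theta$ be an effective vertical divisor. After a modification which does not change the general fiber, there is an integral vertical divisor $\Theta_1\ge\Theta$ such that $C\eta-\Theta_1$ is nef for large $C$. To see this, blow up $f(\Theta)$ in $T$ and pull back a large multiple of the exceptional divisor.

\begin{lem}\label{lem-mass}
Let $G\subset V$ be a horizontal prime divisor whose general fiber is irreducible, and let $\delta>0$. On some modification of $V$ there is a decomposition
\begin{equation}\label{eqn-decomp}
\omega+C\eta=A+[\Delta]
\end{equation}
in which $A$ is nef, $A^d\eta^m<\delta$, and $\Delta$ is an effective $\R$-divisor whose support contains the strict transform of $G$ and meets the general fiber in a connected set.
\end{lem}

\subsection{Proof}
Call a decomposition (\ref{eqn-decomp}) {\it admissible} if it has all the stated properties except possibly $A^d\eta^m<\delta$. Let $\nu$ denote the coefficient of $G$ in $\Delta$. Multiplying (\ref{eqn-decomp}) by $\omega^{d-1}\eta^m$ shows that $\nu$ is bounded above, independently of the decomposition. There is an admissible decomposition with $\Delta=\nu_0G$, where $\nu_0>0$ is chosen so that $\omega-\nu_0[G]$ is K\"ahler. Put $\epsilon=\delta/(2d\,\omega^d\eta^m)$. It suffices to show that an admissible decomposition with $A^d\eta^m\ge\delta$ can be replaced by one whose coefficient is at least $\nu+\epsilon\nu_0$.

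We first increase the coefficient. On the general fiber $\omega-A$ is effective, so $A^{d-1}\omega\eta^m\le\omega^d\eta^m$. Apply (K1) to $u=A+C'\eta$ and $v=\epsilon\omega$. The leading coefficient of $u^n-nu^{n-1}v$, as a polynomial in $C'$, is
\[ \binom nm\bigl(A^d\eta^m-d\epsilon A^{d-1}\omega\eta^m\bigr)>0. \]
So $u-v$ is big for large $C'$. Pushing forward to $V$ and enlarging $C$, we find that $(1-\epsilon)\omega+C\eta-\nu[G]\ge0$. Hence $\omega+C\eta-(\nu+\epsilon\nu_0)[G]$ is big. By (K2) there is a new decomposition (\ref{eqn-decomp}) with $A$ K\"ahler and $\Delta$ effective, in which $G$ has coefficient at least $\nu+\epsilon\nu_0$. Increase the coefficients of $\Delta$ slightly to make them rational. After further blowing up, $A$ is nef and $\Delta$ has simple normal crossings.

It remains to restore connectedness. In the general fiber, the connected component of the support of $\Delta$ which contains the fiber of $G$ is invariant under monodromy. So we can write $\Delta=\Delta'+\Delta''+\Theta$, where $\Delta'$ is the horizontal part which cuts out this component, $\Delta''$ is the rest of the horizontal part, and $\Theta$ is vertical. The intersection of $\Delta'$ and $\Delta''$ does not dominate $T$. By blowing up the intersections of their components, and adding the exceptional divisors to $\Theta$, we make $\Delta'$ and $\Delta''$ disjoint.

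Take $\Theta_1\ge\Theta$ as in \S\ref{subsec-vertical}. Enlarge $C$, adding the same multiple of $\eta$ to $A$, so that $\omega+C\eta-[\Theta_1]$ is nef. Choose $q>0$ which clears denominators, and principalize the ideal $\mathcal O(-q\Delta'')+\mathcal O(-q(\Theta_1-\Theta))$. This does not change the general fiber, and it gives
\[ \Delta''=\Theta_2+\Delta''_1,\qquad\Theta_1-\Theta=\Theta_2+\Theta_3. \]
Here all terms are effective, $\Theta_2$ is vertical, and $\Delta''_1$ is disjoint from $\Theta_3$. Set
\[ A'=A+[\Delta''_1]=(\omega+C\eta-[\Theta_1])+[\Theta_3]-[\Delta']. \]
This class is nef by (K3). Indeed, the first expression applies if $S$ is not contained in $\Delta''_1$. The second applies if it is, since $S$ then misses $\Theta_3$ and $\Delta'$. So $\omega+C\eta=A'+[\Delta'+\Theta+\Theta_2]$ is the required admissible decomposition. \qed

\medskip
Now let $E$ be a nef bundle on $V$ whose real first Chern class vanishes on the general fiber of $f$. Let $a=\sigma^k(E)$ be the Segre class (\ref{eqn-segre}), with $1\le k\le m$. For real $(1,1)$-classes $u_1,\dots,u_d$ on a modification of $V$, put
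\[ \Psi(u_1,\dots,u_d)=f_*(a\,u_1\cdots u_d)\in H^{2k}(T;\R). \]

\begin{lem}\label{lem-estimate}
If the $u_i$ are nef then $\Psi(u_1,\dots,u_d)\ge0$, and its mass is at most $C_0\,u_1\cdots u_d\,\eta^m$. The constant $C_0$ depends neither on the $u_i$ nor on the modification. Moreover $\Psi$ vanishes if one argument is $\eta$ or the class of a vertical divisor.
\end{lem}

\subsection{Proof}
By (\ref{eqn-segre}), we have $\Psi\ge0$ if one argument is nef or effective and the others are nef.

The class $L=c^1(E)$ is nef \cite{DPS}, and $L\omega^{d-1}\eta^m=0$. Let $u=C\eta+\epsilon\omega$ with $C\ge1\ge\epsilon>0$. Then $u^n\ge C^m\epsilon^d\omega^d\eta^m$, whereas $nu^{n-1}L$ is at most a constant times $C^{m-1}\epsilon^d$. By (K1) there is a $C$ such that $u-L$ is big for all $\epsilon$. Hence $C\eta-L\ge0$.

Let $\beta$ be a product of $n-k$ K\"ahler classes on a modification of $V$, and let $v$ be the sum of $\eta$ and a small K\"ahler class. Apply (K4) on $\mathbb P(E)$ to the classes $\xi$ and $v$ and the product $\xi^{r-1}\beta$. This gives
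\[ (a\beta)(v^k\beta)^{k-1}\le(Lv^{k-1}\beta)^k\le C^k(v^k\beta)^k. \]
So $a\beta\le C^k\eta^k\beta$, and by continuity this holds for products of nef classes. Taking $\beta=u_1\cdots u_d\,\eta^{m-k}$ gives the bound on the mass.

Since $\eta^{m+1}=0$, this bound shows that $\Psi(\eta,u_2,\dots,u_d)=0$ for nef $u_i$, hence for all $u_i$. If $\Theta$ is a vertical prime divisor, then by \S\ref{subsec-vertical} a multiple of $\eta$ is the sum of $[\Theta]$, an effective class and a nef class. For nef $u_i$ the three terms make contributions $\ge0$ whose sum is $0$. So each of them vanishes. \qed

\subsection{Proof of Theorem A in the K\"ahler case}
Let $\alpha=\sigma^k(E)$ with $k\ge1$. We prove the following statement by induction on $d$.
\begin{quote}
$(*_d)$ If the graphs of $g_0,g_1:T\to Z$ lie in an analytic subset $M\subset T\times_YZ$ whose general fiber over $T$ is connected and has dimension $\le d$, then $g_0^*\alpha=g_1^*\alpha$.
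\end{quote}
The case $M=T\times_YZ$ gives the theorem, by \S\ref{sec-weights}. The statement $(*_0)$ is trivial. A surjection of compact K\"ahler manifolds is injective on real cohomology, so we may make any surjective base change on $T$.

We begin by reducing to a family of manifolds. Let $\widetilde M$ be a resolution of the union of the components of $M$ which dominate $T$. Let $g:\widetilde M\to Z$ be the projection, and let $\widetilde M\to T_1\to T$ be the Stein factorization, with $l$ the degree of $T_1$ over $T$. Consider the tuples $(t,x_1,y_1,\dots,x_l,y_l)$ in which $x_j,y_j\in\widetilde M$ lie over a common point of $T_1$ above $t$, and
\[ g(x_1)=g_0(t),\qquad g(y_j)=g(x_{j+1}),\qquad g(y_l)=g_1(t). \]
They form a compact analytic set. It maps onto $T$, because the general fiber of $M$ is connected. Replace $T$ by a resolution of a component which dominates $T$, and consider one link $(x_j,y_j)$ at a time.

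By resolving the main component of $T\times_{T_1}\widetilde M$, we are reduced to the following situation. We have $f:V\to T$ as in \S\ref{subsec-vertical}, a map $g:V\to Z$ with $\tau g=\tau g_0f$, and two distinct meromorphic sections $s_i$ with $gs_i=g_i$. (Families of smaller fiber dimension are covered by $(*_{d-1})$.) Blow up the two sections. Then $V$ contains horizontal prime divisors $G_0,G_1$, with irreducible general fibers, such that $g=g_if$ on $G_i$. We may assume $k\le m$. Put $a=g^*\alpha$. It suffices to prove
\begin{equation}\label{eqn-average}
f_*(a\,\omega^d)=(\omega^d\eta^m)\,g_i^*\alpha\qquad(i=0,1).
\end{equation}

Apply Lemma \ref{lem-mass} to $G=G_i$, and let $S$ be a resolution of a horizontal component of $\Delta$. The graphs of the two maps $g,g_if:S\to Z$ lie in the image of $S\times_T\operatorname{Supp}\Delta$ in $S\times_YZ$. The general fiber of this image over $S$ is connected and has dimension $\le d-1$. By $(*_{d-1})$, the classes $a$ and $f^*g_i^*\alpha$ agree on $S$.

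Now write
\[ \omega^d-A^d=([\Delta]-C\eta)(\omega^{d-1}+\dots+A^{d-1}). \]
Multiply by $a$ and apply $f_*$. By Lemma \ref{lem-estimate}, the class $\eta$ and the vertical components of $\Delta$ contribute nothing. On the horizontal components we may replace $a$ by $f^*g_i^*\alpha$. Hence
\[ f_*(a\,\omega^d)-f_*(a\,A^d)=(\omega^d\eta^m-A^d\eta^m)\,g_i^*\alpha. \]
By Lemma \ref{lem-estimate} again, $f_*(a\,A^d)\ge0$ has mass at most $C_0\delta$. Letting $\delta\to0$ gives (\ref{eqn-average}). \qed

\section{The Baily-Borel compactification}

\subsection{}
Let $Z$ be nonsingular and let $\Delta\subset Z$ be a divisor with normal crossings, with local equation $z$. A Hermitian metric on $E$ over $Z-\Delta$ has {\it logarithmic growth} if, in local frames near $\Delta$, its matrix and the inverse matrix are bounded by a power of $|\log|z||$. The following lemma is well known from the theory of Hodge bundles.

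\begin{lem}\label{lem-metric}
If $E$ has a Griffiths semipositive metric of logarithmic growth, then $E$ is nef.
\end{lem}

\subsection{Proof}
A local weight $\varphi$ of the induced metric on $\mathcal O_{\mathbb P(E)}(1)$ is plurisubharmonic where $z\ne0$, and $|\varphi|=O(\log|\log|z||)$. For $\epsilon>0$ the function $\varphi+\epsilon\log|z|$ is locally bounded above, so it extends as a plurisubharmonic function. Letting $\epsilon\to0$ shows that $dd^c\varphi$ is a positive current. Its Lelong numbers vanish, because $\varphi-\epsilon\log|z|$ is locally bounded below for every $\epsilon>0$. A class which contains a closed positive current with zero Lelong numbers is nef \cite{Dm}. \qed

\subsection{}
Let $X=\Gamma\backslash D$, where $D=G/K$ is a Hermitian symmetric domain and $\Gamma$ is a neat arithmetic group. Let $E$ be the automorphic bundle attached to a representation of $K$. Let $\tau:\overline X_\Sigma\to\overline X$ be a nonsingular projective toroidal resolution \cite{AMRT}. Its fibers are connected, since $\overline X$ is normal.

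Mumford \cite[\S3]{Mu} proved that an invariant metric on $E$ has logarithmic growth with respect to $\overline E_\Sigma$, and that $\overline E_\Sigma$ is compatible with refinement of $\Sigma$. He also proved that the extension $L$ of the canonical bundle is the pullback of an ample line bundle on $\overline X$.

\begin{thm}\label{thm-BB}
The bundle $\overline E_\Sigma$ satisfies the conditions of Theorem B and the hypothesis of Theorem \ref{thm-chow}. The resulting lifts of its Chern classes, to $I^k(\overline X)\subset H^{2k}(\overline X;\C)$ and to $A^k(\overline X)$, do not depend on $\Sigma$.
\end{thm}

\subsection{Proof}
The curvature of an invariant metric is invariant, and the curvature of the canonical bundle of $D$ is positive. So for large $N$, both $\overline E_\Sigma\otimes L^N$ and $\overline E_\Sigma^{\,*}\otimes L^N$ are Griffiths positive over $X$. They are nef by Lemma \ref{lem-metric}. Hence $\overline E_\Sigma$ is numerically flat on the fibers and satisfies (a).

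For unipotence we need the toroidal charts (\cite[Ch.~III]{AMRT}, \cite[\S3]{Mu}). Let $y\in\overline X-X$ be the image of a point $x$ in a rational boundary component $F$. Let $\mathcal U$ be the unipotent radical of the normalizer of $F$, and let $\mathcal Z$ be its center. The open subset $D_F=\mathcal Z(\C)\cdot D$ of the compact dual projects to $F$, and the fiber over $x$ is an orbit of $\mathcal U(\C)$. The stabilizers for this action are unipotent. So on this orbit the homogeneous bundle which defines $E$ has a $\mathcal U(\C)$-invariant complete flag, whose successive quotients have invariant trivializations.

The chart at $F$ is a partial compactification of $(\Gamma\cap\mathcal Z)\backslash D_F$ along the orbits of $\mathcal Z(\C)$. The extension $\overline E_\Sigma$ is locally generated by the $\mathcal Z(\C)$-invariant sections. So the flag and the trivializations extend to the part of the boundary of the chart which maps to $x$ in the Satake partial compactification. Let $\Phi$ be the quotient of this part by $\Gamma\cap\mathcal U$. The pullback of $\overline E_\Sigma$ to $\Phi$ is then unipotent.

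The irreducible components of $\Phi$ are compact, being bundles of complete toric varieties over a compact complex torus. The fiber $\tau^{-1}(y)$ is the quotient of $\Phi$ by the properly discontinuous action of $\Lambda=\Gamma_x/(\Gamma\cap\mathcal U)$, where $\Gamma_x$ is the stabilizer of $x$. Since $\Gamma$ is neat, $\Lambda$ is torsion-free, so $\Phi\to\tau^{-1}(y)$ is a covering.

Let $B\to\tau^{-1}(y)$ be a nonsingular connected projective curve, and let $\widetilde B$ be a connected component of the induced covering. It maps into a single irreducible component of $\Phi$, which is compact. So its stabilizer in $\Lambda$ is finite, hence trivial. Thus $B$ lifts to $\Phi$, and $\overline E_\Sigma$ is unipotent on $B$.

Independence of $\Sigma$ follows from the uniqueness of the lifts, by passing to a common refinement. This also completes the proof of Theorem C. \qed

\medskip
For the tangent bundle, Goresky and Pardon identify the homology image of their lift with a MacPherson Chern class. This too holds in general.

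\begin{cor}\label{cor-log}
Let $Z$ be a test variety, let $\Delta\subset Z$ be a divisor with simple normal crossings, and put $X=Z-\Delta$. Suppose that $\Omega^1_Z(\log\Delta)$ is nef, and that $K_Z+\Delta$ has degree $0$ on every curve contracted by $\tau:Z\to Y$. Then the total Chern class of $T_Z(-\log\Delta)$ has a canonical lift $\bar c^*\in H^*(Y;\C)$. If $\tau$ embeds $X$ as an open subset of $Y$, then $\bar c^*\cap[Y]$ is the MacPherson Chern class $c_*(\mathbf 1_X)$.
\end{cor}

\subsection{Proof}
The lift exists by Proposition \ref{prop-nef}. On $Z$ we have $c^*(T_Z(-\log\Delta))\cap[Z]=c_*(\mathbf 1_X)$ by \cite{A}, \cite{GP}. Apply $\tau_*$, and use the projection formula and the naturality of $c_*$. \qed

\end{document}
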